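\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\bigO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}

\title{Cut sparsifiers of directed planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hagerup, Katajainen, Nishimura, and Ragde (1998) showed that every directed network with $k$ terminals can be replaced by a network on at most $2^{2^k}$ vertices with the same minimum cut values between sets of terminals. For undirected planar networks, much less is needed: $2^{\bigO(k)}$ vertices suffice to preserve these values exactly (Krauthgamer and Rika, 2013), and a number polynomial in $k/\eps$ suffices to preserve them up to a factor $1+\eps$ (Chen and Tan, 2025). For directed planar networks, the best known bound was doubly exponential in both regimes.

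We prove that every directed planar network with $k$ terminals and arbitrary capacities has a cut sparsifier of quality $1+\eps$ with $(k/\eps)^{\bigO(1)}$ vertices, and an exact one with $\bigO(k^28^k)$ vertices. We also obtain exact sparsifiers with $2^{\bigO(k)}$ vertices for directed networks on a fixed surface and for those with no $K_7$ minor.
\end{abstract}

\section{Introduction}

A \emph{network} is a directed graph $G$ with nonnegative arc capacities and a set $T$ of $k\geq2$ vertices called \emph{terminals}. For $A\subseteq T$, let $f_G(A)$ be the minimum capacity of a directed cut from $A$ to $T\setminus A$. A \emph{cut sparsifier of quality $q$} is a network $H$ with the same terminals such that
\[
f_G(A)\leq f_H(A)\leq q\,f_G(A)\qquad\text{for every }A\subseteq T.
\]
Sparsifiers of quality $1$ are called \emph{exact}, or \emph{mimicking networks}. A sparsifier is \emph{contraction-based} if it arises from $G$ by identifying the vertices in each class of a partition of $V(G)$. The classes are not required to be connected.

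Hagerup, Katajainen, Nishimura, and Ragde~\cite{HKNR} introduced mimicking networks for directed graphs and showed that $2^{2^k}$ vertices are always enough. The later improvements~\cite{CE,KhR} are still doubly exponential. Planar graphs are the most studied class for which one can do substantially better. Krauthgamer and Rika~\cite{KR13,KR20} proved that undirected planar networks have exact sparsifiers with $\bigO(k4^k)$ vertices, and Karpov, Pilipczuk, and Zych-Pawlewicz~\cite{KPZ} proved that $2^{\Omega(k)}$ vertices can be necessary. Chen and Tan~\cite{CT} then showed that a small error removes the exponential dependence: quality $1+\eps$ can be reached with $k\cdot(\log k/\eps)^{\bigO(1)}$ vertices.

These upper bounds rely on the capacities being symmetric. A minimum cut in a planar graph corresponds to a union of cycles in the dual graph, and in the undirected case the cycles of two minimum cuts meet in only $\bigO(k)$ paths. In the directed case, two such cycles may run in opposite directions and cross arbitrarily many times. Moreover, a directed cycle cannot in general be rerouted cheaply through a nearby portal. To our knowledge, it was open whether directed planar networks admit anything smaller than the general doubly exponential bound, either exactly or with quality $1+\eps$.

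\subsection*{Our contributions}

Our main result is that polynomial size suffices for quality $1+\eps$. Planarity, genus, and minors always refer to the underlying undirected graph.

\begin{theorem}\label{thm:approx}
For every $\eps\in(0,1]$, every directed planar network with $k$ terminals has a contraction-based cut sparsifier of quality $1+\eps$ with $(k/\eps)^{\bigO(1)}$ vertices.
\end{theorem}

The bound depends neither on the number of vertices nor on the capacities. For exact sparsifiers we obtain a single-exponential bound.

\begin{theorem}\label{thm:exact}
Every directed network of Euler genus $g$ with $k$ terminals has an exact contraction-based cut sparsifier with $\bigO((k+g)^2\,8^k)$ vertices.
\end{theorem}

The single-exponential behavior extends beyond surfaces. The \emph{shallow vortex grid} of order $t$ is the Cartesian product of a cycle on $4t$ vertices and a path on $t$ vertices, together with the edges $u_{4i-3}u_{4i-1}$ and $u_{4i-2}u_{4i}$ for $1\leq i\leq t$, where $u_1\dots u_{4t}$ is the first copy of the cycle. A minor of such a graph is a \emph{shallow-vortex minor}. An example is $K_7$, see~\cite{TW}.

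\begin{theorem}\label{thm:minor}
Let $H$ be a shallow-vortex minor. Every directed $H$-minor-free network with $k$ terminals has an exact contraction-based cut sparsifier with $2^{\bigO_H(k)}$ vertices.
\end{theorem}

As far as we know, Theorem~\ref{thm:minor} is new for undirected networks too. Table~\ref{tab} compares our bounds with the previous ones.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c c c c c|}
\hline
\bf Directed networks & \bf Quality & \bf Previous & \bf This paper & \bf Lower bound\\
\hline
Planar & $1+\eps$ & $2^{2^{\bigO(k)}}$ & $(k/\eps)^{\bigO(1)}$ & $\Omega(k^2)$, Thm.~\ref{thm:lower}\\
Euler genus $g$ & $1$ & $2^{2^{\bigO(k)}}$ & $\bigO((k+g)^28^k)$ & $2^{\Omega(k)}$~\cite{KPZ}\\
$K_7$-minor-free & $1$ & $2^{2^{\bigO(k)}}$ & $2^{\bigO(k)}$ & $2^{\Omega(k)}$~\cite{KPZ}\\
\hline
\end{tabular}
\caption{Number of vertices of contraction-based cut sparsifiers.}
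\label{tab}
\end{table}

All three theorems rest on a counting result, Theorem~\ref{thm:profiles}. It says that if $m$ vertex sets in a graph on a surface have pairwise differences with few components, then their Venn diagram has only polynomially many nonempty cells, however often their boundaries cross.

To prove Theorem~\ref{thm:approx}, we find near-minimum cuts for all $2^k$ sets of terminals whose indicator vectors span a space of polynomial dimension, and we apply the counting result to a basis. The dimension is small as soon as the terminals lie in a connected subgraph of which only a few edges are ever cut. We build such a subgraph from random paths of flows, one scale of cut values at a time.

\subsection*{Related works}

For undirected planar networks with all terminals on one face, Goranci, Henzinger, and Peng~\cite{GHP} gave exact sparsifiers of size $\bigO(k^2)$. For general directed graphs with integer capacities, the matroid method of Kratsch and Wahlstr\"om~\cite{KW} gives exact sparsifiers of size polynomial in the total capacity at the terminals. Our Lemma~\ref{lem:essential} is a scale-invariant form of their argument, which goes back to Lov\'asz~\cite{Lov}. Like He, Li, and Wahlstr\"om~\cite{HLW}, we use two tensor factors and an ordering.

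Theorem~\ref{thm:profiles} is related to results on \emph{non-piercing} regions in the plane, whose pairwise differences are connected. Such families have dual VC-dimension at most $4$, see P\'alv\"olgyi and Z\'olomy~\cite{PZ}. We need to allow $k$ components while keeping the exponent of $m$ independent of $k$.

\subsection*{Paper organization}

Section~\ref{sec:prelim} contains definitions and basic lemmas. The counting result is proved in Section~\ref{sec:profiles}, and Theorems~\ref{thm:exact} and~\ref{thm:minor} are deduced from it in Section~\ref{sec:exact}. Section~\ref{sec:tools} develops tools that are valid in every network. They are combined with planarity in Section~\ref{sec:approx} to prove Theorem~\ref{thm:approx}. Section~\ref{sec:lower} discusses lower bounds, and Section~\ref{sec:conclusion} lists two open problems.

\section{Preliminaries}\label{sec:prelim}

We represent a network by a simple undirected graph $G=(V,E)$ in which every edge $uv$ carries two arcs $(u,v)$ and $(v,u)$, with capacities $c(u,v),c(v,u)\geq0$. For $S\subseteq V$, we write $c(S)$ for the total capacity of the arcs from $S$ to $V\setminus S$. We say that $S$ \emph{cuts} an edge if it contains exactly one of its ends. For $A\subseteq T$, an \emph{$A$-cut} is a set $S$ with $S\cap T=A$. Thus $f(A)=f_G(A)$ is the minimum of $c(S)$ over all $A$-cuts $S$.

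\subsection{Profiles}

Let $\cS$ be a family of subsets of $V$. The \emph{profile} of a vertex $v$ on $\cS$ is $\{S\in\cS\mid v\in S\}$. The \emph{rank} of $\cS$ is the dimension of the real vector space spanned by the indicator vectors $\one_S$ for $S\in\cS$. A \emph{basis} of $\cS$ is a subfamily whose indicator vectors form a basis of this space. Two vertices with the same profile on a basis have the same profile on $\cS$. In particular, an edge that is cut by a member of $\cS$ is also cut by a member of the basis.

We call $\cS$ \emph{$q$-good} if, for every $A\subseteq T$, it contains an $A$-cut of capacity at most $qf(A)$. The following observation is the construction of~\cite{HKNR}.

\begin{lemma}\label{lem:identify}
If $\cS$ is $q$-good, then identifying vertices with equal profiles on $\cS$ gives a cut sparsifier of quality $q$.
\end{lemma}

\begin{proof}
Distinct terminals have distinct profiles. Every $A$-cut of the resulting network lifts to an $A$-cut of $G$ with the same capacity, and every member of $\cS$ is such a lift.
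\end{proof}

Our task is therefore to find good families with few profiles.

\subsection{Generic networks}

A network is \emph{generic} if $G$ is connected, all capacities are positive rationals, and distinct sets of arcs have distinct total capacities. In a generic network, distinct $A$-cuts have distinct capacities.

When looking for a $q$-good family with at most $N$ profiles, we may first add vertices and edges of capacity zero, and restrict the family to the original vertices afterwards. Once $G$ is connected, we may also assume that it is generic. Indeed, take generic capacities $c_n$ converging to $c$. There are finitely many families of subsets of $V$, so a single family with at most $N$ profiles is $q$-good for infinitely many $c_n$, and hence for $c$.

Let $G$ be generic, let $F\subseteq E$, and let $A\subseteq T$. We denote by $S_A^F$ the $A$-cut of minimum capacity among those that cut no edge of $F$, provided that there is one. We write $S_A=S_A^\emptyset$. Note that $S^F_\emptyset=\emptyset$ and $S^F_T=V$. The next lemma is a directed counterpart of the two-cutset lemma in~\cite{KR13}.

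\begin{lemma}\label{lem:difference}
In a generic network, every component of $G[S_A^F\setminus S_B^F]$ contains a terminal. In particular, this graph has at most $k$ components, and $S_A^F\subseteq S_B^F$ if $A\subseteq B$.
\end{lemma}

\begin{proof}
Let $S=S_A^F$ and $S'=S_B^F$, and suppose that $K$ is the vertex set of a component of $G[S\setminus S']$ with no terminal. An edge of $F$ has both or neither of its ends in $S\setminus S'$, so it is not cut by $K$. Hence the $A$-cut $S\setminus K$ and the $B$-cut $S'\cup K$ cut no edge of $F$. We claim that
\[
c(S\setminus K)+c(S'\cup K)\leq c(S)+c(S').
\]
Only arcs between $K$ and a vertex $w\notin K$ matter, and for these we have $w\notin S\setminus S'$. If $w$ lies in both or neither of $S$ and $S'$, then the arc contributes equally to the two sides. If $w\in S'\setminus S$, then it contributes nothing to the left side. This proves the inequality, which contradicts the uniqueness of the two optimal cuts.
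\end{proof}

\section{Counting profiles on surfaces}\label{sec:profiles}

A family $\cS$ of vertex sets of a graph $G$ is \emph{$k$-tame} if it contains $\emptyset$ and $V(G)$, and $G[S\setminus S']$ has at most $k$ components for all $S,S'\in\cS$. The complements of the members of a $k$-tame family form a $k$-tame family as well.

\begin{theorem}\label{thm:profiles}
In a graph of Euler genus at most $g$, the number of profiles on a $k$-tame family of $m$ sets is $\bigO((k+g)^2m^3)$.
\end{theorem}

We first reduce to triangulations. The graph $G$ is a subgraph of a triangulation $G'$ of a surface of Euler genus at most $g$. Partition $V(G')$ into connected sets that each contain exactly one vertex of $G$, and replace every $S\in\cS$ by the union of the parts that it meets. The new family is $k$-tame in $G'$ and has the same profiles. So we assume in the rest of this section that $G$ is a triangulation.

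We use two standard facts about the surface. An embedded forest does not separate it. An embedded graph $\Gamma$ with $\kappa$ components has at least
\begin{equation}\label{eq:euler}
|E(\Gamma)|-|V(\Gamma)|+\kappa+1-g
\end{equation}
faces.

Let $R\in\cS$. In every triangle with two edges cut by $R$, join the midpoints of these two edges. This produces disjoint simple closed curves, the \emph{boundary curves} of $R$. Each of them has an \emph{inner} side, towards $R$, and an \emph{outer} side. The \emph{inner end} of an edge cut by $R$ is its end in $R$. Each of $G[R]$ and $G-R$ has at most $k$ components, so the union of the curves has at most $2k$ faces. By~\eqref{eq:euler}, there are at most $2k+g$ boundary curves.

\begin{lemma}\label{lem:alternation}
Let $R,S,S'\in\cS$ and let $C$ be a boundary curve of $R$. Color an edge crossed by $C$ red if its inner end is in $S\setminus S'$, and blue if its inner end is in $S'\setminus S$. Suppose that the midpoints of $t$ blue edges split $C$ into $t$ open segments, each of which crosses a red edge. Then $t\leq5k+2g$.
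\end{lemma}

\begin{proof}
We first find many segments that cross an edge of $G[S\setminus S']$. Let $\Gamma_1$ be the union of $C$, a maximal spanning forest of $G[R\setminus S]$, and the $t$ half-edges that join the chosen midpoints to the corresponding inner ends. These inner ends lie in $R\setminus S$. We have $|E(\Gamma_1)|-|V(\Gamma_1)|\geq t-k$, so $\Gamma_1$ has at least $t-k+2-g$ faces.

Deleting the $t$ segments from $\Gamma_1$ leaves a forest, so every face is incident with a segment. The whole outer side of $C$ is incident with a single face. Every other face $\Omega$ is incident with the inner side of a segment. It therefore contains the inner end of a red edge, and so it meets a component $K$ of $G[S\setminus S']$. The drawing of $K$ can meet $\Gamma_1$ only in the open segments. Hence either $K$ lies in $\Omega$, or an edge of $K$ crosses a segment that has $\Omega$ on its inner side. The first alternative holds for at most $k$ faces, and in the second one, distinct faces give distinct segments. Thus the number $t'$ of segments that cross an edge of $G[S\setminus S']$ satisfies
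\[
t'\geq t-2k+1-g.
\]

We may assume that $t'\geq1$. Select one such edge for each of the $t'$ segments. A selected edge has one end in $R\setminus S'$ and the other in $S\setminus R$. Let $\Gamma_2$ consist of the selected edges and of maximal spanning forests of the disjoint graphs $G[R\setminus S']$ and $G[S\setminus R]$. By~\eqref{eq:euler}, $\Gamma_2$ has at least $t'-2k+2-g$ faces.

Deleting the selected edges from $\Gamma_2$ leaves a forest, so every face is incident with a selected edge. The curve $C$ meets $\Gamma_2$ only where it crosses the selected edges. Hence every face contains a piece of $C$ between two consecutive selected edges. This piece crosses a blue edge. Since $S'\setminus S$ is disjoint from $V(\Gamma_2)$, the face contains the inner end of that blue edge, and with it a whole component of $G[S'\setminus S]$. So $\Gamma_2$ has at most $k$ faces. It follows that $t'\leq3k+g-2$, and thus $t\leq 5k+2g$.
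\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profiles}]
Fix $R\in\cS$ and a boundary curve $C$ of $R$. Let $u_1,\dots,u_n$ be the inner ends of the edges crossed by $C$, in their order along $C$. We bound the number of their profiles.

Start with any linear order on $\cS$. For $i=1,\dots,n$, move the sets containing $u_i$ in front of the other sets, using adjacent transpositions and preserving the order within both groups. After step $i$, the profile of $u_i$ is a prefix of the current order. A set $S$ overtakes a set $S'$ at step $i$ only if $u_i\in S\setminus S'$. So the steps at which $S$ and $S'$ are transposed correspond to alternately red and blue edges, and by Lemma~\ref{lem:alternation} there are at most $10k+4g+1$ of them. An adjacent transposition changes only one prefix. Hence $u_1,\dots,u_n$ have at most
\[
m+1+(10k+4g+1)\binom m2
\]
profiles. Summing over all $R$ and $C$, the inner ends of cut edges have $\bigO((k+g)^2m^3)$ profiles. By complementation, the same bound holds for the outer ends.

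Finally, $G$ is connected. So if there are at least two profiles, then each of them occurs at an end of an edge cut by some member of $\cS$.
\end{proof}

\section{Exact sparsifiers}\label{sec:exact}

\subsection{Graphs on surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We may assume that $G$ is generic. By Lemma~\ref{lem:difference}, the $1$-good family $\{S_A\mid A\subseteq T\}$ is $k$-tame. Apply Theorem~\ref{thm:profiles} with $m=2^k$, and then Lemma~\ref{lem:identify}.
\end{proof}

\subsection{Excluding a shallow-vortex minor}

In a tree decomposition with bags $\beta(x)$, an \emph{adhesion set} is the intersection of the bags of two adjacent nodes. The \emph{torso} $G_x$ is obtained from $G[\beta(x)]$ by turning the adhesion sets at $x$ into cliques.

\begin{theorem}[Thilikos and Wiederrecht~\cite{TW}]\label{thm:TW}
For every shallow-vortex minor $H$ there is an integer $p$ with the following property. Every $H$-minor-free graph has a tree decomposition whose adhesion sets have size at most $p$, and in which every torso $G_x$ has a set $Z_x$ of at most $p$ vertices such that $G_x-Z_x$ has Euler genus at most $p$.
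\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
The components of $G$ can be treated separately, and those without terminals can be left outside all cuts. So we may assume that $G$ is generic. Take a tree decomposition as in Theorem~\ref{thm:TW} and root it. For each terminal, mark a node whose bag contains it, and close the marked set under lowest common ancestors. The resulting set $M$ has at most $2k$ nodes, and every component of the tree minus $M$ has at most two neighbors in $M$.

Let $T'=T\cup\bigcup_{x\in M}Z_x$ and $k'=|T'|\leq(2p+1)k$. Let $\cS=\{S_A\mid A\subseteq T'\}$ be the family of minimum cuts for the terminal set $T'$. This family is also $1$-good for $T$.

First we count the profiles within a bag $\beta(x)$ with $x\in M$. For $\sigma\subseteq Z_x$, let $\cS_\sigma=\{S\in\cS\mid S\cap Z_x=\sigma\}$. By Lemma~\ref{lem:difference}, all members of $\cS_\sigma$ lie between its two members $S^-=S_\sigma$ and $S^+=S_{\sigma\cup(T'\setminus Z_x)}$. Let $W=\beta(x)\cap(S^+\setminus S^-)$. This set avoids $Z_x$, so $G_x[W]$ has Euler genus at most $p$. A connected subgraph of $G$ meets $\beta(x)$ in a set that is empty or connected in $G_x$. Hence, by Lemma~\ref{lem:difference}, the family $\{S\cap W\mid S\in\cS_\sigma\}$ is $k'$-tame in $G_x[W]$. By Theorem~\ref{thm:profiles}, the vertices of $\beta(x)$ have at most $2+\bigO((k'+p)^28^{k'})$ profiles on $\cS_\sigma$.

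We multiply these bounds over the at most $2^p$ choices of $\sigma$ and sum over $x\in M$. This shows that the vertices of $B=\bigcup_{x\in M}\beta(x)$ have at most $N=2^{\bigO_p(k)}$ profiles on $\cS$.

Now let $K$ be a component of $G-B$. It contains no vertex of $T'$. Its neighborhood lies in at most two adhesion sets, and so has size at most $2p$. If $S,S'\in\cS$ agree on this neighborhood, then they agree on $K$, since otherwise a component of $G[S\setminus S']$ or $G[S'\setminus S]$ would lie in $K$. Thus the profile of a vertex of $K$ is determined by a Boolean function of $2p$ variables together with the profiles of $2p$ vertices of $B$. Altogether there are at most $N+2^{2^{2p}}N^{2p}=2^{\bigO_p(k)}$ profiles, and Lemma~\ref{lem:identify} concludes the proof.
\end{proof}

\section{Tools for arbitrary networks}\label{sec:tools}

Planarity plays no role in this section. All capacities and numerical parameters are rational, and $1/\eps$ is a positive integer.

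\subsection{Essential edges}

We use the representability of strict gammoids, applied to a line digraph.

\begin{theorem}[Mason~\cite{Mas}]\label{thm:gammoid}
Let $\Sigma$ be a set of arcs in a directed multigraph. Call a set $B$ of arcs \emph{linked} if there are $|B|$ arc-disjoint directed trails, each starting with an arc of $\Sigma$ and ending with an arc of $B$. Then one can assign a vector $x_a\in\mathbb{R}^{|\Sigma|}$ to every arc $a$ so that $B$ is linked if and only if $(x_a)_{a\in B}$ is linearly independent.
\end{theorem}

\begin{lemma}\label{lem:essential}
Let $K,\Delta>0$. For $j=1,\dots,r$, let $S_j$ be a minimum $A_j$-cut and let $u_jv_j$ be an edge with $u_j\in S_j$ and $v_j\notin S_j$. Suppose that for every $j$,
\begin{enumerate}[label=(\roman*)]
\item $c(S_j)+\Delta\leq K$;
\item every $A_j$-cut that does not cut $u_jv_j$ has capacity at least $c(S_j)+\Delta$; and
\item $S_j$ cuts no edge $u_iv_i$ with $i>j$.
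\end{enumerate}
Then $r\leq(kK/\Delta)^2$.
\end{lemma}

\begin{proof}
The statement is invariant under scaling, so we may assume that $K$, $\Delta$, and all capacities are integers. Replace every arc $a$ by $c(a)$ parallel arcs. For each terminal, add $K$ \emph{source arcs} that enter it from a new vertex. For each $v\in V$, add $\Delta$ \emph{probes} at $v$, which are arcs from $v$ to a new vertex. Apply Theorem~\ref{thm:gammoid} with $\Sigma$ the set of source arcs. Let $L(v)\subseteq\mathbb{R}^{kK}$ be the span of the vectors of the probes at $v$.

Let $B_j$ consist of the arcs from $S_j$ to $V\setminus S_j$ and the source arcs of the terminals in $T\setminus A_j$. Let $\pi_j$ be the quotient map of $\mathbb{R}^{kK}$ by the span of the vectors of $B_j$. We claim that
\begin{equation}\label{eq:quotient}
\dim\pi_j(L(u_j))=\Delta,\qquad\text{and}\qquad\pi_j(L(v))=0\ \text{ for all }v\in V\setminus S_j.
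\end{equation}

For the first assertion, we show that $B_j$ together with the probes at $u_j$ is linked. Each source arc in $B_j$ is a trail by itself. The other $c(S_j)+\Delta$ arcs all have their tails in $S_j$, and we reach them from the source arcs of $A_j$ through $S_j$. By Menger's theorem, it suffices to check that every $S'\subseteq S_j$ defines a cut of size at least $c(S_j)+\Delta$ in this flow problem. If $A_j\not\subseteq S'$, then the cut contains $K$ source arcs, and we use~(i). Otherwise $S'$ is an $A_j$-cut. If $u_j\in S'$, then the size is $c(S')+\Delta\geq c(S_j)+\Delta$. If $u_j\notin S'$, then the size is $c(S')$, and we use~(ii).

For the second assertion, every trail from a source arc to a probe at $v\notin S_j$ contains an arc of $B_j$. So $B_j$ is linked, but $B_j$ together with this probe is not. This proves~\eqref{eq:quotient}.

Now repeat the construction with all arcs of $G$ reversed and with $V\setminus S_j$ and $T\setminus A_j$ in place of $S_j$ and $A_j$. We obtain subspaces $L'(v)$ of $\mathbb{R}^{kK}$ and linear maps $\pi'_j$ such that $\dim\pi'_j(L'(v_j))=\Delta$ and $\pi'_j(L'(v))=0$ for all $v\in S_j$.

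Let $W_j=L(u_j)\otimes L'(v_j)$. The image of $W_j$ under $\pi_j\otimes\pi'_j$ has dimension $\Delta^2$. For $i>j$, condition~(iii) gives $u_i\notin S_j$ or $v_i\in S_j$, so this map vanishes on $W_i$. Hence
\[
\dim\sum_{i\geq j}W_i\ \geq\ \Delta^2+\dim\sum_{i>j}W_i
\]
for every $j$. Therefore $r\Delta^2\leq(kK)^2$.
\end{proof}

\subsection{Freezing edges}

Suppose that each of exponentially many cuts uses only a few edges of a set $Y$. The next lemma shows that, at a small additive cost, all of them together can be made to use only a few edges of $Y$. We forbid the edges one at a time. To keep the errors from accumulating on a single cut, we use an exponential potential, in the spirit of the reweighting method of Chazelle and Welzl~\cite{CW}.

\begin{lemma}\label{lem:freeze}
Let $Y\subseteq E$, let $\lambda>0$, let $h$ be a positive integer, and let $\cA$ be a family of subsets of $T$. Suppose that every $A\in\cA$ has an $A$-cut $Q_A$ with $c(Q_A)\leq2\lambda$ that cuts at most $h$ edges of $Y$. Then there is $U\subseteq Y$ with $|U|\leq(kh/\eps)^{\bigO(1)}$ such that every $A\in\cA$ has an $A$-cut of capacity at most $c(Q_A)+\eps\lambda$ that cuts no edge of $Y\setminus U$.
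\end{lemma}

\begin{proof}
Set
\[
\mu=\frac{6h}{\eps},\qquad B=\left\lceil k+4\mu\bigl(1+\ln(h2^k)\bigr)\right\rceil,\qquad\Delta=\frac{\eps\lambda}{2B},\qquad M=\mu\left(\frac{8kB}{\eps}\right)^2.
\]
Obtain $c'$ from $c$ by adding $\eps\lambda/(2h)$ to both arcs of every edge of $Y$. For $U\subseteq Y$, let $f_U(A)$ be the minimum of $c'(S)$ over the $A$-cuts $S$ that cut no edge of $Y\setminus U$, with $\min\emptyset=\infty$. Let $U_0$ be the set of edges of $Y$ that are cut by some $Q_A$. Then $|U_0|\leq h2^k$, and $f_{U_0}(A)\leq c(Q_A)+\eps\lambda/2$ for all $A\in\cA$. Define
\[
w_U(A)=\exp\left(\frac{f_U(A)-f_{U_0}(A)}{\Delta}\right)\qquad\text{and}\qquad\Phi(U)=\sum_{A\in\cA}w_U(A).
\]
Let $U\subseteq U_0$ be a smallest set such that
\begin{equation}\label{eq:potential}
\Phi(U)\leq2^k\prod_{i=|U|+1}^{|U_0|}\left(1+\frac{4\mu}{i}\right).
\end{equation}
Such a set exists, since $U_0$ satisfies~\eqref{eq:potential}. The right side is at most $\exp(B)$. So for all $A\in\cA$,
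\[
f_U(A)\leq f_{U_0}(A)+B\Delta\leq c(Q_A)+\eps\lambda\leq3\lambda.
\]
As $c\leq c'$, it only remains to show that $|U|\leq2M$.

For each $A\in\cA$, fix a cut $R_A$ attaining $f_U(A)$. Since $c'(R_A)\leq3\lambda$, it cuts at most $\mu$ edges of $U$. Call $e\in U$ \emph{essential} if $f_{U\setminus\{e\}}(A)\geq f_U(A)+\Delta$ for some $A\in\cA$. We call such a set $A$ a \emph{witness} for $e$. If $A$ is a witness for $e$, then $R_A$ cuts $e$.

\begin{claim}
At most $M$ edges are essential.
\end{claim}
\begin{proof}
While some essential edge has not been discarded, pick one, say $e_j$, with a witness $A_j$. Then discard the at most $\mu$ edges of $U$ that are cut by $R_{A_j}$. Consider the network obtained from $c'$ by giving capacity $4\lambda$ to both arcs of every edge of $Y\setminus U$. In this network, $R_{A_j}$ is a minimum $A_j$-cut. Every $A_j$-cut that does not cut $e_j$ has capacity at least $\min\{4\lambda,f_{U\setminus\{e_j\}}(A_j)\}\geq f_U(A_j)+\Delta$. So Lemma~\ref{lem:essential} applies with $K=4\lambda$, and there are at most $(4k\lambda/\Delta)^2=M/\mu$ rounds.
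\end{proof}

Suppose that $|U|>2M$. Then at least half of the edges of $U$ are not essential. By averaging, one of these edges $e$ satisfies
\[
\sum_{A\in\cA:\ R_A\text{ cuts }e}w_U(A)\leq\frac{2\mu}{|U|}\,\Phi(U).
\]
Removing $e$ from $U$ multiplies each term of this sum by at most $\exp(1)<3$, and does not change the other terms of $\Phi$. Hence $\Phi(U\setminus\{e\})\leq(1+4\mu/|U|)\,\Phi(U)$. So $U\setminus\{e\}$ satisfies~\eqref{eq:potential}, contrary to the choice of $U$.
\end{proof}

\subsection{Connecting the terminals}

A random path of a large flow rarely crosses a cheap cut. Where no large flow is available, there is a very cheap cut, and it can be used to push all other cuts out of the way. The following lemma combines these two observations.

\begin{lemma}\label{lem:connect}
Let $Y$ be a connected subgraph of $G$ containing $T$, and let $\tau>0$. There are a set $X\subseteq V\setminus T$, a subgraph $Y^\circ$ of $Y$, and a random subgraph $P$ of $G$ such that
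\begin{enumerate}[label=(\roman*)]
\item $c(S\setminus X)\leq c(S)+2k\tau$ for every $S\subseteq V$;
\item all but at most $3k$ edges of $Y^\circ$ have both ends in $X$;
\item $Y^\circ\cup P$ is always connected and contains $T$; and
\item every $S\subseteq V$ cuts at most $2k+4k^2c(S)/\tau$ edges of $P$ in expectation.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $Z\subseteq V$ \emph{light} if there is a set $X_Z$ with $Z\subseteq X_Z\subseteq V\setminus T$ such that the arcs entering $X_Z$ have total capacity at most $\tau$. Otherwise, call $Z$ \emph{heavy}. The empty set is light, and every set containing a terminal is heavy.

For each pair of terminals $a,b$, take a path from $a$ to $b$ in $Y$. Split it into vertex-disjoint \emph{pieces} by repeatedly removing the shortest heavy prefix. The first piece is $\{a\}$ and the last piece ends with $b$. Every piece becomes light when its last vertex is removed.

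We associate with each piece $Z$ a terminal $t(Z)$ and a random directed path $P_Z$ from $t(Z)$ to $Z$. If $Z$ contains a terminal, then this terminal is its last vertex. We take it as $t(Z)$ and let $P_Z$ be trivial. Otherwise, since $Z$ is heavy, the max-flow min-cut theorem gives a flow of value $\tau$ from $T$ to $Z$. Decompose this flow into weighted paths, and let $t(Z)$ be a terminal at which paths of total weight at least $\tau/k$ start. Choose $P_Z$ among these paths with probability proportional to weight. Then every arc $(u,v)$ lies on $P_Z$ with probability at most $kc(u,v)/\tau$. A directed path enters a set $S$ at most once more often than it leaves it. So $S$ cuts at most $1+2kc(S)/\tau$ edges of $P_Z$ in expectation.

Form a multigraph on $T$ with an edge $t(Z)t(Z')$ for any two consecutive pieces $Z,Z'$ of one of our paths. This multigraph is connected, so we may choose a spanning tree. For each of its $k-1$ edges, with corresponding pieces $Z$ and $Z'$, do the following:
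\begin{itemize}
\item add to $Y^\circ$ the subpath formed by $Z$ and $Z'$;
\item add to $P$ the paths $P_Z$ and $P_{Z'}$; and
\item add to $X$ the sets that witness the lightness of $Z$ and $Z'$ without their last vertices.
\end{itemize}
An arc leaving $S\setminus X$ either leaves $S$ or enters one of the at most $2k$ sets added to $X$, which gives~(i). In each subpath, at most three edges are incident with the last vertex of $Z$ or of $Z'$, which gives~(ii). Each subpath is joined by $P$ to both $t(Z)$ and $t(Z')$, which gives~(iii). Finally, (iv) follows by summing over the at most $2k$ random paths.
\end{proof}

\section{Approximate sparsifiers of planar graphs}\label{sec:approx}

We now prove Theorem~\ref{thm:approx}. By Section~\ref{sec:prelim}, we may assume that $G$ is a generic plane triangulation. We keep the assumption that $1/\eps$ is an integer and construct a sparsifier of quality $1+6\eps$. The theorem then follows by rescaling $\eps$.

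\subsection{Families of small rank}

The next lemma amounts to cutting the plane open along a subgraph that connects the terminals, as in~\cite{BKM}. We then use the description of minimum cuts by shortest dual paths, which is known for undirected networks with all terminals on one face~\cite{KR20,CT}.

\begin{lemma}\label{lem:rank}
Let $Y$ be a connected subgraph of $G$ containing $T$, let $U\subseteq E(Y)$, and let $F=E(Y)\setminus U$. Then the family of all cuts $S_A^F$ that exist has rank at most $4|U|^2+1$.
\end{lemma}

\begin{proof}
Let $D$ be the dual digraph. Its vertices are the faces of $G$, and every arc $a$ of $G$ gives an arc of length $c(a)$ from the face on the left of $a$ to the face on its right. Obtain $D_0$ from $D$ by deleting the arcs that come from edges of $Y$. Since $G$ is generic, shortest paths in $D_0$ are unique. Call a face a \emph{portal} if it is incident with an edge of $U$. There are at most $2|U|$ portals.

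Let $S=S_A^F$ and let $z$ be the indicator vector of the arcs leaving $S$. In $D$, these arcs form vertex-disjoint directed cycles. After deleting the arcs that come from $U$, we are left with cycles of $D_0$ and with paths of $D_0$ between portals. We claim that no cycle is left and that all these paths are shortest paths of $D_0$.

Suppose not. Remove the remaining cycles from $z$ and replace each path by a shortest one. This gives a nonnegative integer circulation $z'$ in $D$ of total length less than $c(S)$, which agrees with $z$ on the arcs that come from $Y$. The function $z'(u,v)-z'(v,u)$ sums to zero around every face of $G$. Since $G$ is a plane graph, there is a function $\varphi:V\to\mathbb{Z}$ with
\[
\varphi(u)-\varphi(v)=z'(u,v)-z'(v,u)\qquad\text{for all }uv\in E.
\]
The function $\one_S$ satisfies the same equations with $z$ in place of $z'$. As $Y$ is connected, we may add a constant to $\varphi$ so that $\varphi=\one_S$ on $V(Y)$. Then $S'=\{v\mid\varphi(v)\geq1\}$ is an $A$-cut that cuts no edge of $F$. Every arc $(u,v)$ leaving $S'$ has $\varphi(u)>\varphi(v)$, and hence $z'(u,v)\geq1$. So $c(S')<c(S)$, a contradiction.

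Thus $z$ lies in the space spanned by the $2|U|$ arcs that come from $U$ and the at most $2|U|(2|U|-1)$ shortest paths between distinct portals. This space does not depend on $A$ and has dimension at most $4|U|^2$. The vector $(\one_S(u)-\one_S(v))_{(u,v)}$ is a linear function of $z$, and it determines $\one_S$ up to an additive constant. The bound on the rank follows.
\end{proof}

\subsection{One scale}

\begin{lemma}\label{lem:onescale}
There is a number $d=(k/\eps)^{\bigO(1)}$ such that the following holds for every rational $\lambda>0$. For all $A\subseteq T$ with $f(A)\leq\lambda$, one can choose $A$-cuts $R_A$ with $c(R_A)\leq f(A)+2\eps\lambda$ that form a family of rank at most $d$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:connect} with $Y=G$ and $\tau=\eps\lambda/(2k)$. For every $A$ with $f(A)\leq\lambda$, let $Q_A=S_A\setminus X$. This is an $A$-cut with $c(Q_A)\leq f(A)+\eps\lambda\leq2\lambda$. It cuts no edge with both ends in $X$. So the expected number of edges of $Y^\circ\cup P$ that it cuts is at most
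\[
3k+2k+16k^3/\eps\leq21k^3/\eps.
\]
By Markov's inequality, it cuts at most $h=42k^3/\eps$ of these edges with probability at least $1/2$.

Take $k+1$ independent copies $Y_0,\dots,Y_k$ of $Y^\circ\cup P$. Since $2^k\cdot2^{-(k+1)}<1$, there is an outcome in which every $A$ under consideration can be assigned to an index $i$ such that $Q_A$ cuts at most $h$ edges of $Y_i$. For each $i$, apply Lemma~\ref{lem:freeze} to $E(Y_i)$ and the sets assigned to $i$, and let $U_i$ be the resulting set. Let $F_i=E(Y_i)\setminus U_i$.

If $A$ is assigned to $i$, then $R_A=S_A^{F_i}$ exists and has capacity at most $f(A)+2\eps\lambda$. By Lemma~\ref{lem:rank}, these cuts form a family of rank at most $\sum_{i}(4|U_i|^2+1)\leq(k/\eps)^{\bigO(1)}$.
\end{proof}

\subsection{All scales}

The cuts obtained so far are optimal under different constraints, so their union need not be tame. Our last step finds one connected subgraph that serves all scales. We then optimize all cuts once more under a single constraint.

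\begin{proof}[Proof of Theorem~\ref{thm:approx}]
For distinct terminals $a,b$, let $\nu(a,b)$ be the value of a maximum flow from $a$ to $b$. For $\emptyset\neq A\subsetneq T$, flow decomposition gives
\[
0<\max_{a\in A,\,b\in T\setminus A}\nu(a,b)\ \leq\ f(A)\ \leq\ k^2\max_{a\in A,\,b\in T\setminus A}\nu(a,b).
\]
Hence there are $s=\bigO(k^2\log k)$ integer powers of two $\lambda_1<\dots<\lambda_s$ such that every such $A$ lies in one of the families
\[
\cA_j=\{A\subseteq T\mid\lambda_j/2<f(A)\leq\lambda_j\}.
\]
Let $d$ be as in Lemma~\ref{lem:onescale}, and let $b=3k+34sdk^3/\eps$.

\begin{claim}
For every $j\in\{0,\dots,s\}$, there are a connected subgraph $Y_j$ containing $T$ and $A$-cuts $R'_A$ for $A\in\cA_1\cup\dots\cup\cA_j$ such that
\begin{enumerate}[label=(\roman*)]
\item $c(R'_A)\leq f(A)+3\eps\lambda_i$ for all $i\leq j$ and $A\in\cA_i$;
\item these cuts form a family of rank at most $jd$; and
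\item at most $jb$ edges of $Y_j$ are cut by at least one of them.
\end{enumerate}
\end{claim}

\begin{proof}
For $j=0$, take $Y_0=G$. Let $j\geq1$, and keep the cuts that have already been constructed. Apply Lemma~\ref{lem:onescale} with $\lambda=\lambda_j$ to obtain cuts $R_A$. Apply Lemma~\ref{lem:connect} with $Y=Y_{j-1}$ and $\tau=\eps\lambda_j/(2k)$ to obtain $X$, $Y^\circ$, and $P$. For $A\in\cA_j$, let $R'_A=R_A\setminus X$. Then (i) holds. Deleting $X$ acts linearly on indicator vectors, so the new cuts form a family of rank at most $d$, and (ii) holds.

Since $Y^\circ$ is a subgraph of $Y_{j-1}$, the old cuts together cut at most $(j-1)b$ of its edges. The new cuts avoid $X$, so together they cut at most $3k$ of its edges.

It remains to consider $P$. Fix a basis of the family of all old and new cuts. It has at most $sd$ members, each of capacity at most $4\lambda_j$. By Lemma~\ref{lem:connect}, each member cuts at most $2k+32k^3/\eps\leq34k^3/\eps$ edges of $P$ in expectation. An edge that is cut by some $R'_A$ is cut by a member of the basis. So for some outcome of $P$, at most $34sdk^3/\eps$ edges of $P$ are cut by at least one $R'_A$. With this outcome, $Y_j=Y^\circ\cup P$ satisfies~(iii).
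\end{proof}

Apply the claim with $j=s$. Let $U$ be the set of edges of $Y_s$ that are cut by some $R'_A$, and let $F=E(Y_s)\setminus U$. For $A\in\cA_i$, the cut $S_A^F$ exists and satisfies
\[
c(S_A^F)\leq c(R'_A)\leq f(A)+3\eps\lambda_i\leq(1+6\eps)f(A).
\]
So $\cS=\{S_A^F\mid A\subseteq T\}$ is $(1+6\eps)$-good. It is $k$-tame by Lemma~\ref{lem:difference}, and it has rank at most $4(sb)^2+1$ by Lemma~\ref{lem:rank}. Apply Theorem~\ref{thm:profiles} to a basis of $\cS$ together with $\emptyset$ and $V$. The number of profiles on $\cS$ is then
\[
\bigO\bigl(k^2(sb)^6\bigr)=(k/\eps)^{\bigO(1)},
\]
and Lemma~\ref{lem:identify} completes the proof.
\end{proof}

\section{Lower bounds}\label{sec:lower}

A contraction-based sparsifier of an undirected network is itself undirected. So the planar lower bound of~\cite{KPZ} shows that the dependence on $k$ in Theorem~\ref{thm:exact} must be exponential.

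For approximate sparsifiers, one might hope to match the near-linear size obtained in~\cite{CT} for undirected networks. This cannot be done by identifying vertices. The obstruction is the directed grid, which was used in~\cite{GHP} for reachability-preserving minors.

\begin{theorem}\label{thm:lower}
For every $n\geq2$, there is a directed planar network with $4n-4$ terminals such that every contraction-based cut sparsifier of finite quality has $n^2$ vertices.
\end{theorem}

\begin{proof}
Take the vertex set $\{1,\dots,n\}^2$, with arcs of capacity one from $(i,j)$ to $(i+1,j)$ and to $(i,j+1)$. The terminals are the boundary vertices. Suppose that distinct vertices $(i,j)$ and $(i',j')$ are identified. By symmetry, we may assume that $i<i'$. Let $A$ be the set of terminals with first coordinate at least $i'$. Then $f(A)=0$. After the identification, however, there is a directed walk of positive capacity from $(i',1)\in A$ through the identified vertex to $(i,n)\in T\setminus A$. So every $A$-cut of the sparsifier has positive capacity, and its quality is not finite.
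\end{proof}

\section{Conclusion}\label{sec:conclusion}

The polynomial in Theorem~\ref{thm:approx} has large degree. Its proof also examines all $2^k$ sets of terminals, so it does not give a polynomial-time construction. This leads to our first problem.

\begin{problem}
Does every directed planar network have a cut sparsifier of quality $1+\eps$ with $k^2(\log k/\eps)^{\bigO(1)}$ vertices? Can one of size $(k/\eps)^{\bigO(1)}$ be found in polynomial time?
\end{problem}

Planarity enters the proof of Theorem~\ref{thm:approx} only through Theorem~\ref{thm:profiles} and Lemma~\ref{lem:rank}. This suggests the second problem.

\begin{problem}
For fixed $t$, does every directed $K_t$-minor-free network have a cut sparsifier of quality $1+\eps$ with $(k/\eps)^{\bigO_t(1)}$ vertices?
\end{problem}

\end{document}
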